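\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mn}{\mathbb N}
\newcommand{\mc}{\mathbb C}
\newcommand{\me}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bdd}{\mathcal B}
\newcommand{\fin}{\mathcal F}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spr}{\operatorname{spr}}

\begin{document}
\title{Removing the eigenvalues of Banach space operators by compact perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
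\maketitle

\begin{abstract}
On a Hilbert space, every Riesz operator is the sum of a compact and a quasinilpotent operator (West, 1966), and every bounded operator has a compact perturbation whose spectrum is its Weyl spectrum (Stampfli, 1974, answering a question of Salinas). It is an old problem to extend these theorems to Banach spaces. We prove Stampfli's theorem for all $K$-convex spaces and all spaces with the uniform approximation property, and hence for all uniformly convex spaces, all $L_p$-spaces with $1\le p\le\infty$ and all spaces $C(\Omega)$. We also prove West's theorem whenever the space or its dual fails to have finite cotype. Together with the recent solution of the cotype--cotype conjecture, this settles West's problem for every Banach space with the approximation property. The eigenvalues are removed by finite rank perturbations whose determinants have prescribed poles and no zeros in a given set.
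\end{abstract}

\section{Introduction}

A bounded operator $T$ on a complex Banach space $X$ is a \emph{Riesz operator} if $\lambda-T$ is Fredholm for all $\lambda\neq0$. Every sum of a compact and a quasinilpotent operator has this property. West \cite{West} proved the converse for Hilbert spaces: each Riesz operator admits a decomposition
\begin{equation}\label{west}
T=K+Q,\qquad K\text{ compact},\quad \sigma(Q)=\{0\}.
\end{equation}
For a general operator $T$, the part of the spectrum which survives every compact perturbation is the \emph{Weyl spectrum} $\sigma_W(T)$, the set of those $\lambda$ for which $\lambda-T$ is not Fredholm of index zero. Salinas asked whether a single compact operator $K$ can remove all the other points, so that
\begin{equation}\label{stampfli}
\sigma(T+K)=\sigma_W(T).
\end{equation}
Stampfli \cite{Stampfli} showed that on a Hilbert space it can. For Riesz operators this is West's theorem.

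The Hilbert space arguments rest on orthogonal triangularization, and the question of what remains true in Banach spaces has been studied since West's paper, see \cite{BMSW}. We will prove the following results.
\begin{enumerate}
\item[(A)] If $X$ is $K$-convex or has the uniform approximation property, then (\ref{stampfli}) can be achieved for \emph{every} bounded operator (Theorem \ref{thmA}).
\item[(B)] If $X$ or $X^*$ has no finite cotype, or if $X$ has the approximation property, then every Riesz operator has a decomposition (\ref{west}) (Theorem \ref{thmB}).
\end{enumerate}
In (B) the norm of $K$ is at most a constant times the spectral radius of $T$. The statement on the approximation property uses the cotype--cotype theorem from the recent preprint \cite{OAI}. Nothing else in this paper depends on that preprint. Our hypotheses do not include all Banach spaces, and Section 5 describes the spaces which are left out.

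Let us compare this with earlier work. Laurie and Radjavi \cite{LR} obtained (\ref{west}) in any Banach space when the eigenvalues decay fast enough. Davidson and Herrero \cite{DH} treated $c_0$, $\ell_p$ with $p<\infty$, and spaces with similar block decompositions. Zhong \cite{Zhong} proved (\ref{west}) in all $B$-convex spaces, which are the same as the $K$-convex ones. So (A) extends Zhong's theorem from Riesz operators to all operators. In the spaces of \cite{DH,Zhong}, every infinite-dimensional subspace contains well complemented copies of $\ell_p^n$ for some $p$. This fails in $L_1[0,1]$ and $C[0,1]$. We know of no earlier proof of (\ref{west}) for these two spaces or for general spaces with a basis, and of none of (\ref{stampfli}) for $L_p[0,1]$ with $p\neq2$.

Our method comes from the work of Demuth, Hanauska, Hansmann and Katriel \cite{DHHK} on counting eigenvalues. They absorb one part of a perturbation into the unperturbed operator, without losing control of the resolvent, and read off the eigenvalues from the determinant of the remaining finite rank part. They also observe that a rank one perturbation of the shift can be given a prescribed determinant. We use this reduction in the opposite direction. The absorbed part will act as a long shift on approximate eigenvectors of $T$. The remaining part, which has arbitrarily small norm, is designed so that its determinant has poles at the unwanted eigenvalues and no zeros away from $\sigma_W(T)$. The principle that a long nilpotent block can absorb an eigenvalue is familiar from \cite{Herrero,DH}. The new points are the construction of such blocks with control of the norm, also when the approximate eigenvectors span badly complemented subspaces, and an area estimate which lets us work near all points of $\partial\sigma_W(T)$ at once.

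Section 2 collects the facts that we will quote. In Section 3 we show that eigenvalues can be removed whenever suitable shifts exist, and in Section 4 we construct these shifts and prove (A) and (B). Section 5 discusses the scope of the results.

\section{Preliminaries}

Throughout, $X$ is an infinite-dimensional complex Banach space, and $\bdd(X)$ and $\fin(X)$ are the bounded and the finite rank operators on $X$. Norm limits of finite rank operators are called \emph{approximable}. They are compact. We write $u\otimes\psi$ for the operator $x\mapsto\psi(x)u$, $\rho(T)$ for the resolvent set, $\spr(T)$ for the spectral radius, and $R(\lambda)=(\lambda-T)^{-1}$.

\subsection{The Weyl spectrum}

The following facts from Fredholm theory can be found in \cite[Chapter IV]{Kato}. The set $\sigma_W(T)$ is compact, non-empty and invariant under compact perturbations. Let $\rho_W(T)$ be its complement. If $\lambda\in\rho_W(T)$, then $\lambda-T$ can be made invertible by a finite rank perturbation of arbitrarily small norm. If a component of $\rho_W(T)$ meets $\rho(T)$, then the spectrum in this component consists of isolated eigenvalues of finite algebraic multiplicity. For a Riesz operator we have $\sigma_W(T)=\{0\}$ and $\|T^k\|_e^{1/k}\to0$, where $\|\cdot\|_e$ is the distance to the compact operators.

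Let $\mu\in\partial\sigma_W(T)$. By the stability of the index, $T-\mu$ is not semi-Fredholm, so it is not bounded below on any closed subspace of finite codimension. Mazur's construction of basic sequences \cite[Section 1.a]{LT} therefore gives the next lemma.

\begin{lemma}\label{mazur}
Let $\mu_k\in\partial\sigma_W(T)$ and $\eps_k>0$ for $k\in\mn$. There is a normalized basic sequence $(g_k)$ with basis constant at most $2$ and $\|(T-\mu_k)g_k\|\le\eps_k$. In particular, for $\mu\in\partial\sigma_W(T)$ there are infinite-dimensional subspaces on which $T-\mu$ has arbitrarily small norm.
\end{lemma}

\subsection{Perturbation determinants}

Let $T_1\in\bdd(X)$ and $T_2=T_1+\sum_{j=1}^m u_j\otimes\psi_j$. For $\lambda\in\rho(T_1)$ put
\begin{equation}\label{det}
d(\lambda)=\det\Big(\delta_{jj'}-\psi_j\big((\lambda-T_1)^{-1}u_{j'}\big)\Big)_{j,j'=1}^m.
\end{equation}

\begin{prop}\label{WA}
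A point $\lambda\in\rho(T_1)$ lies in $\rho(T_2)$ if and only if $d(\lambda)\neq0$. Let $B\subset\rho_W(T_1)$ be a closed disk with $\partial B\subset\rho(T_1)\cap\rho(T_2)$. Then the winding number of $d$ along $\partial B$ equals $n_B(T_2)-n_B(T_1)$, where $n_B$ counts the eigenvalues in $B$ with algebraic multiplicity.
\end{prop}

This is the Weinstein--Aronszajn formula \cite[Section IV.6]{Kato}, combined with the argument principle.

\subsection{Classes of Banach spaces}

We refer to \cite{DJT,HNVW} for cotype and $K$-convexity. By the Maurey--Pisier theorem, a space without finite cotype contains $2$-isomorphic copies of $\ell_\infty^n$ for all $n$. By a theorem of Pisier, $X$ is $K$-convex if and only if it does not contain the spaces $\ell_1^n$ uniformly. In particular, uniformly convex spaces are $K$-convex.

Let $\gamma_l$ be finitely many independent standard complex Gaussian variables, and let $\Gamma\subset L_2(X)$ be the space of all sums $\sum\gamma_lx_l$. A functional $\xi\in\Gamma^*$ is given by a family $(y_l)$ in $X^*$, through $\xi(\sum\gamma_lx_l)=\sum y_l(x_l)$. If $X$ is $K$-convex, then the Gaussian projection is bounded on $L_2(X)$ and $X^*$ has finite cotype. So there are finite constants $k_X\ge1$, $C_X$ and $q$, depending only on $X$, with
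\begin{equation}\label{kconv}
C_X^{-1}\Big(\sum_l\|y_l\|^q\Big)^{1/q}\le\Big\|\sum_l\overline{\gamma_l}\,y_l\Big\|_{L_2(X^*)}\le k_X\|\xi\|_{\Gamma^*}.
\end{equation}

The space $X$ has the \emph{uniform approximation property} if there is a constant $\Lambda$ such that, for every finite-dimensional $E\subset X$, some $U\in\fin(X)$ with $\|U\|\le\Lambda$ is the identity on $E$ and has rank bounded in terms of $\dim E$ alone. All spaces $L_p$ with $1\le p\le\infty$, and all spaces $C(\Omega)$ with $\Omega$ compact, have this property \cite{PR}.

Finally, we state the cotype--cotype theorem.

\begin{theorem}[\cite{OAI}]\label{cc}
A non-zero real Banach space with the approximation property is $K$-convex if and only if both the space and its dual have finite cotype.
\end{theorem}

Passing to the underlying real space shows that the same holds for complex spaces.

\section{Eigenvalues as poles of a determinant}

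We first isolate what is needed from the geometry of $X$.

\begin{definition}\label{shifts}
An operator $T\in\bdd(X)$ \emph{admits shifts with constant} $c>0$ if, for all $n,m\in\mn$, $\mu_1,\dots,\mu_n\in\partial\sigma_W(T)$ and $\kappa_1,\dots,\kappa_n>0$, there is a number $b$ with the following property. For every $N\ge2$, all compact sets $D\subset X$ and $F\subset\rho(T)$, and every $\eta>0$, there exist $S\in\fin(X)$ and a biorthogonal system
\[
h^{\nu,t}\in X,\quad\varphi^{\nu,t}\in X^*\qquad(\nu=(i,j),\ 1\le i\le n,\ 1\le j\le m,\ 1\le t\le N)
\]
such that, with $h^{\nu,N+1}:=0$,
\begin{enumerate}
\item[(S1)] $\|S\|\le c\,(\sum_i\kappa_i^2)^{1/2}$, $\ \|h^{\nu,1}\|\le b$ and $\|\varphi^{\nu,t}\|\le b$,
\item[(S2)] $\|(T-\mu_i)h^{\nu,t}\|\le\eta$ and $\|Sh^{\nu,t}-\kappa_ih^{\nu,t+1}\|\le\eta$,
\item[(S3)] $\|Sx\|\le\eta$ for $x\in D$,
\item[(S4)] $\|(SR(\lambda))^N\|\le\eta$ for $\lambda\in F$.
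\end{enumerate}
\end{definition}

It is essential that the bound on $\|S\|$ involves neither the number $m$ of chains at each point nor their length $N$. For $\delta>0$ we put
\[
F_\delta=\{\lambda:\dist(\lambda,\sigma_W(T))\ge\delta\},\qquad
\omega(\delta)=\big|\{\lambda:0<\dist(\lambda,\sigma_W(T))<2\delta\}\big|^{1/2},
\]
where $|\cdot|$ denotes area. Both are unchanged by compact perturbations of $T$. The sets in the definition of $\omega$ are bounded and decrease to the empty set, so $\omega(\delta)\to0$ as $\delta\to0$.

\begin{theorem}\label{abstract}
Suppose that all operators in $T+\fin(X)$ admit shifts with constant $c$, and let $\delta>0$ be such that $F_\delta\subset\rho(T)$. Then there is an approximable operator $K$ with
\[
\sigma(T+K)=\sigma_W(T),\qquad\|K\|\le14c\,\omega(\delta).
\]
\end{theorem}

The proof has two steps. We first remove finitely many eigenvalues by a finite rank perturbation, and then pass to a limit. The determinant in the first step is modelled on the reciprocal of a Weierstrass primary factor.

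\begin{lemma}\label{model}
Let $\varrho\ge1$ and $\tau>0$. There are $N\ge2$ and a function
\[
f(w)=1-\frac{\alpha w}{1-w}-\sum_{t=1}^N\beta_tw^t,\qquad0<|\alpha|\le\tau,\quad|\beta_t|\le2^t\tau,
\]
which has no zeros in $|w|\le\varrho$.
\end{lemma}

\begin{proof}
The entire functions $e_L(w)=\exp(-\sum_{k=1}^Lw^k/k)$ have no zeros. As $L\to\infty$ they tend to $1-w$ uniformly on $|w|\le1/2$, and $e_L(1)\to0$. Taking $L$ large, and then a Taylor polynomial $p$ of $e_L$ of high degree, we obtain $p(0)=1$, $p\neq0$ on $|w|\le\varrho$, $|p(1)|\le\tau/2$, and $|p(w)/(1-w)-1|\le\tau/2$ for $|w|\le1/2$. Put $f=p/(1-w)$ and $\alpha=-p(1)$. Then $1-f(w)-\alpha w/(1-w)$ is a polynomial which vanishes at $0$ and is bounded by $\tau$ on $|w|\le1/2$. Cauchy's estimate gives the bound on its coefficients $\beta_t$.
\end{proof}

\begin{prop}\label{step}
Under the assumptions of Theorem \ref{abstract}, let $0<\delta'<\delta$, let $D\subset X$ be compact and let $\eps>0$. Then there is $K\in\fin(X)$ with
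\[
F_{\delta'}\subset\rho(T+K),\qquad\|K\|\le7c\,\omega(\delta),\qquad\sup_{x\in D}\|Kx\|\le\eps.
\]
\end{prop}

\begin{proof}
It suffices to remove the spectrum from the compact set
\[
E=\{\lambda\in F_{\delta'}:|\lambda|\le\|T\|+7c\,\omega(\delta)\}.
\]
This set meets finitely many components of $\rho_W(T)$. By successive finite rank perturbations, of arbitrarily small total norm, we arrange that each of them meets the resolvent set. The inclusion $F_\delta\subset\rho(T)$ persists, because $R$ is bounded on $F_\delta$. The estimates below leave room for this preliminary perturbation, and we call the resulting operator $T$ again.

Now $\sigma(T)\cap E$ consists of finitely many isolated eigenvalues $\lambda_1,\dots,\lambda_m$, repeated according to algebraic multiplicity. We may assume $m\ge1$. Let $\Pi$ be the Riesz projection for this set. Choose a basis $x_1,\dots,x_m$ of its range in which $T$ is triangular with diagonal $\lambda_1,\dots,\lambda_m$, and write $\Pi=\sum x_j\otimes x_j^*$. Surround the distinct eigenvalues by disjoint closed disks in $\rho_W(T)$ which contain no other spectrum. Let $E'$ be the union of $E$ and these disks, and let $F$ be $E'$ with the interiors of the disks removed. Then $F$ is a compact subset of $\rho(T)$.

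\emph{The points $\mu_i$.} Each distance $\dist(\lambda_j,\sigma_W(T))$ is less than $\delta$. Consider the open disks centred at the $\lambda_j$ with these distances as radii. Go through them in order of decreasing radius, and keep a disk if it is disjoint from those kept before. Let $r_1,\dots,r_n$ be the radii of the disks that are kept, and let $\mu_i\in\partial\sigma_W(T)$ lie on the boundary of the $i$th one. These disks are disjoint and lie in the set defining $\omega(\delta)$, so $\pi\sum r_i^2\le\omega(\delta)^2$. The disk around $\lambda_j$ meets a kept disk of at least the same radius, say the one with index $i(j)$. Hence $|\lambda_j-\mu_{i(j)}|\le3r_{i(j)}$. With $\kappa_i=12r_i$ and $z_j=\lambda_j-\mu_{i(j)}$ we obtain
\begin{equation}\label{area}
|z_j|\le\frac{\kappa_{i(j)}}4,\qquad\Big(\sum_i\kappa_i^2\Big)^{1/2}\le\frac{12}{\sqrt\pi}\,\omega(\delta)<6.8\,\omega(\delta).
\end{equation}
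Let $b$ be the number provided by Definition \ref{shifts}. Put $w_j(\lambda)=z_j/(\lambda-\mu_{i(j)})$, and choose $\varrho\ge1$ with $|w_j|\le\varrho$ on $E'$ for all $j$.

\emph{The perturbation.} For $\tau>0$ take $f$ and $N$ from Lemma \ref{model}. For $0<\eta<1/2$ apply Definition \ref{shifts} to $N$, $D\cup\{x_1,\dots,x_m\}$ and $F$. We use only the chains $\nu=(i(j),j)$, and denote their elements by $h^{j,t}$ and $\varphi^{j,t}$. Define
\[
u_j=x_j+h^{j,1},\qquad
\psi_j=\alpha z_jx_j^*+\sum_{t=1}^N\beta_t\,z_j^t\,\kappa_{i(j)}^{1-t}\;\varphi^{j,t}\circ(I-\Pi),
\]
and $K=S+\sum_ju_j\otimes\psi_j$. By (\ref{area}) and (S1),
\[
\|u_j\|\le\|x_j\|+b,\qquad\|\psi_j\|\le\tau\kappa_{i(j)}\big(\|x_j^*\|+b\|I-\Pi\|\big).
\]
These bounds do not depend on $N$ or $\eta$. In view of (S1), (S3) and (\ref{area}), we can therefore fix $\tau$ so small that $\|K\|\le6.9c\,\omega(\delta)$ and $\sup_D\|Kx\|\le\eps/2$ for all small $\eta$. This fixes $f$ and $N$. In the rest of the proof, $o(1)$ refers to $\eta\to0$ and is uniform in $\lambda\in F$.

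\emph{Absorbing $S$.} By (S4), the operator $I-sSR(\lambda)$ is invertible for $0\le s\le1$ and $\lambda\in F$, with inverse
\[
\big(I-(sSR(\lambda))^N\big)^{-1}\sum_{k<N}(sSR(\lambda))^k.
\]
So $F\subset\rho(T+sS)$, and $R_1(\lambda)=(\lambda-T-S)^{-1}$ is bounded on $F$ independently of $\eta$. For each of the closed disks $B$ chosen above, the Riesz projection of $T+sS$ depends continuously on $s$. Hence
\begin{equation}\label{same}
n_B(T+S)=n_B(T).
\end{equation}

\emph{The determinant.} We claim that
\begin{equation}\label{res}
R_1(\lambda)u_j=R(\lambda)x_j+\sum_{t=1}^N\frac{\kappa_{i(j)}^{t-1}}{(\lambda-\mu_{i(j)})^t}\,h^{j,t}+o(1).
\end{equation}
Indeed, $R(\lambda)x_j$ lies in the range of $\Pi$, so by (S3) the operator $\lambda-T-S$ maps it to $x_j+o(1)$. Applied to the sum, this operator gives by (S2) a telescoping sum with value $h^{j,1}+o(1)$. Since $R_1$ is bounded, (\ref{res}) follows. Moreover, $T-\mu_i$ commutes with $\Pi$ and is invertible on its range, so (S2) implies $\Pi h^{j,t}=o(1)$. Biorthogonality now yields
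\[
\psi_j\big(R_1(\lambda)u_{j'}\big)=\alpha z_j\,x_j^*\big(R(\lambda)x_{j'}\big)+\delta_{jj'}\sum_{t=1}^N\beta_tw_j(\lambda)^t+o(1).
\]
The matrix $\big(z_jx_j^*(R(\lambda)x_{j'})\big)$ is triangular, with diagonal entries $z_j/(\lambda-\lambda_j)=w_j/(1-w_j)$. So the determinant (\ref{det}) for $T_1=T+S$ and $T_2=T+K$ satisfies
\[
d(\lambda)=\prod_{j=1}^mf\big(w_j(\lambda)\big)+o(1).
\]
The product has no zeros in $E'$, and the only pole of its $j$th factor in $E'$ is a simple one at $\lambda_j$. For small $\eta$ it follows that $d\neq0$ on $F$ and that the winding number of $d$ along each $\partial B$ is $-n_B(T)$. Proposition \ref{WA} and (\ref{same}) give $F\subset\rho(T+K)$ and $n_B(T+K)=0$. Thus $E'\subset\rho(T+K)$.
\end{proof}

When we iterate, a perturbation need not be small compared with the inverse of the current resolvent norm. The set $D$ is what prevents eigenvalues from reappearing in the limit.

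\begin{proof}[Proof of Theorem \ref{abstract}]
Starting from $T_0=T$ and $\delta_0=\delta$, we construct $T_{j+1}=T_j+K_j$ and $\delta_j>0$ with $F_{\delta_j}\subset\rho(T_j)$. Given $T_j$, let $R_j$ be its resolvent and $M_j=\sup_{F_{\delta_j}}\|R_j\|$. Choose $\delta_{j+1}\le\delta_j/2$ with
\[
\omega(\delta_{j+1})\le\omega(\delta_j)/2,\qquad7c\,\omega(\delta_{j+1})M_j\le1/8.
\]
Let $D_0=\{0\}$. For $j\ge1$ let $D_j$ be the closure of
\[
\{(R_j(\lambda)-R_{j-1}(\lambda))x:\ \lambda\in F_{\delta_{j-1}},\ \|x\|\le1\}.
\]
This set is compact, because $R_j-R_{j-1}=R_{j-1}K_{j-1}R_j$, the operator $K_{j-1}$ has finite rank, and $R_{j-1}$ is norm continuous on $F_{\delta_{j-1}}\cup\{\infty\}$. Proposition \ref{step} gives $K_j\in\fin(X)$ with $F_{\delta_{j+1}}\subset\rho(T_{j+1})$, $\|K_j\|\le7c\,\omega(\delta_j)$ and $\sup_{D_j}\|K_jx\|\le1/8$.

The operator $K=\sum K_j$ is approximable and $\|K\|\le14c\,\omega(\delta)$. For $j\ge1$ and $\lambda\in F_{\delta_{j-1}}$ we have
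\[
\|K_jR_j(\lambda)\|\le\|K_j\|M_{j-1}+\tfrac18\le\tfrac14,\qquad
\sum_{i>j}\|K_iR_j(\lambda)\|\le14c\,\omega(\delta_{j+1})M_j\le\tfrac14.
\]
So $\lambda-T-K=\big(I-\sum_{i\ge j}K_iR_j(\lambda)\big)(\lambda-T_j)$ is invertible. The sets $F_{\delta_j}$ exhaust $\rho_W(T)$, which completes the proof.
\end{proof}

\begin{rem}\label{dual}
Suppose that $X=Y^*$, that $T$ is the adjoint of a Riesz operator, and that in each application of Definition \ref{shifts} the operator $S$ and the functionals $\varphi^{\nu,t}$ can be chosen weak$^*$ continuous. Then $K$ is the adjoint of an approximable operator on $Y$. Indeed, $\rho_W(T)$ is connected, so no preliminary perturbation is needed in Proposition \ref{step}. The projection $\Pi$ and the functionals $x_j^*$ are weak$^*$ continuous, and hence by induction so is every $K_j$.
\end{rem}

\section{The theorems of Stampfli and West in Banach spaces}

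We can now state our main results.

\begin{theorem}\label{thmA}
Let $X$ be $K$-convex or have the uniform approximation property. Then for every $T\in\bdd(X)$ there is an approximable operator $K$ with $\sigma(T+K)=\sigma_W(T)$.
\end{theorem}

\begin{theorem}\label{thmB}
Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $X$ is $K$-convex or has the uniform approximation property,
\item[(ii)] $X$ has no finite cotype,
\item[(iii)] $X^*$ has no finite cotype,
\item[(iv)] $X$ has the approximation property.
\end{enumerate}
Then every Riesz operator on $X$ has the form $T=K+Q$, where $K$ is approximable, $\sigma(Q)=\{0\}$ and $\|K\|\le C\spr(T)$. The constant $C$ depends only on $X$.
\end{theorem}

In view of Theorem \ref{abstract}, our task is to construct shifts. We give three constructions, and the first two rely on the following lemma.

\begin{lemma}\label{blocks}
Suppose that for all $\mu_1,\dots,\mu_n\in\partial\sigma_W(T)$ and $\kappa_1,\dots,\kappa_n>0$ there is a number $b$ with the following property. For all $M\in\mn$ and $\eta>0$ there is a biorthogonal system $v_{i,l}\in X$, $w_{i,l}\in X^*$ $(i\le n,\ l\le M)$, with norms at most $b$, such that $\|(T-\mu_i)v_{i,l}\|\le\eta$ and
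\begin{equation}\label{perm}
\Big\|\sum_{i=1}^n\kappa_i\sum_{l\in A}v_{i,\pi(l)}\otimes w_{i,l}\Big\|\le c\Big(\sum_i\kappa_i^2\Big)^{1/2}
\end{equation}
for every $A\subset\{1,\dots,M\}$ and every injection $\pi:A\to\{1,\dots,M\}$. Then $T$ admits shifts with constant $2c$.
\end{lemma}

\begin{proof}
Fix $m$, $N$, $D$ and $F$. The restrictions to $D$ of the functionals of norm at most $b$ form a totally bounded subset of $C(D)$. So, given $\eta$, for large $M$ there are $2mN$ distinct indices $l(j,t)$, $l'(j,t)$ such that all the functionals
\[
\varphi^{(i,j),t}=w_{i,l(j,t)}-w_{i,l'(j,t)}
\]
are bounded by $\eta$ on $D$. They are biorthogonal to the vectors $h^{(i,j),t}=v_{i,l(j,t)}$. The operator
\[
S=\sum_{\nu=(i,j)}\ \sum_{t<N}\kappa_i\,h^{\nu,t+1}\otimes\varphi^{\nu,t}
\]
is a difference of two operators of the form (\ref{perm}). This gives (S1), with $2c$ and $2b$, and (S2) and (S3) hold with errors $O(\eta)$. For $\lambda\in F$ we have $R(\lambda)h^{\nu,t}=(\lambda-\mu_i)^{-1}h^{\nu,t}+O(\eta)$. Hence $(SR(\lambda))^{N-1}h^{\nu,t}=O(\eta)$ for $t\ge2$, and so $(SR(\lambda))^N=O(\eta)$. The implied constants do not depend on $M$, and $\eta$ is arbitrary.
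\end{proof}

\subsection{Spaces without finite cotype}

Here we use a power of $T$ to carry copies of $\ell_\infty^M$ into the approximate kernel of $T$. The blocking argument is that of James \cite{James}.

\begin{prop}\label{cotype}
If $X$ has no finite cotype, then every Riesz operator $T$ on $X$ admits shifts with constant $5$. If $X$ is a dual space, then $S$ and the $\varphi^{\nu,t}$ can be chosen weak$^*$ continuous.
\end{prop}

\begin{proof}
Let $\tilde X$ be an ultrapower of $X$ along a free ultrafilter on $\mn$, and let $\tilde T$ be the operator induced by $T$. By the Maurey--Pisier theorem there is an isomorphic embedding $J_0:c_0\to\tilde X$. Let $Z_l\subset c_0$ consist of the sequences whose first $l$ entries vanish, and put
\[
a_k=\lim_{l\to\infty}\|\tilde T^kJ_0|_{Z_l}\|.
\]
Compact operators on $X$ induce compact operators on $\tilde X$, and the restrictions to $Z_l$ of a compact operator on $c_0$ tend to zero in norm. Hence $a_k\le\|J_0\|\,\|T^k\|_e$, so $a_k^{1/k}\to0$, while $a_0>0$. Given $\eta>0$, there is thus a $k$ with $a_k>0$ and $a_{k+1}<\eta a_k$.

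Put $J_1=a_k^{-1}\tilde T^kJ_0$, and choose $l$ with $\|J_1|_{Z_l}\|<9/8$ and $\|\tilde TJ_1|_{Z_l}\|<\eta$. Since $J_1$ has norm at least $1$ on every $Z_{l'}$, there are $nM$ disjointly supported unit vectors in $Z_l$ whose images have norm greater than $7/8$. Passing to representatives, we obtain $J:\ell_\infty^{nM}\to X$ with $\|J\|\le9/8$, such that the images $v_{i,l}$ of the unit vectors satisfy $\|v_{i,l}\|\ge7/8$ and $\|Tv_{i,l}\|\le\eta$.

For $a\in\ell_\infty^{nM}$, let $a'$ arise from $a$ by changing the signs of all entries except one of largest modulus. Then
\[
\|Ja\|\ge\|J(a+a')\|-\|Ja'\|\ge\tfrac58\|a\|_\infty.
\]
So the coordinate functionals extend to functionals $w_{i,l}\in X^*$ of norm at most $2$. In a dual space Helly's lemma provides weak$^*$ continuous extensions with this bound. The operator in (\ref{perm}) has norm at most $\frac94\max\kappa_i$, and Lemma \ref{blocks} applies.
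\end{proof}

\subsection{$K$-convex spaces}

For $n=1$, the hypothesis of Lemma \ref{blocks} follows from the theorem of Figiel and Tomczak-Jaegermann \cite{FT} on complemented Euclidean subspaces. Applying that theorem at each point separately would only give the bound $C\sum\kappa_i$, which cannot be controlled by the area. We combine its method with a weighted form of the extremal argument behind the Kadets--Snobar theorem \cite{KS}.

\begin{prop}\label{Kprop}
If $X$ is $K$-convex, then every $T\in\bdd(X)$ admits shifts with constant $12k_X$.
\end{prop}

\begin{proof}
We verify the hypothesis of Lemma \ref{blocks}. Put $\kappa^2=\sum\kappa_i^2$ and $\theta_i=\kappa_i^2/\kappa^2$, and write $|a|$ for the Euclidean norm. Fix $M$ and $\eta$. By Lemma \ref{mazur} there are infinite-dimensional subspaces $Y_i$ with $\|(T-\mu_i)|_{Y_i}\|\le\eta/2$. Let $0<s\le s'$ be small numbers, to be chosen below. By Dvoretzky's theorem there are independent finite Gaussian sums $V_i=\sum_p\gamma_{i,p}x_{i,p}$, with $x_{i,p}\in Y_i$, such that $\|V_i\|_{L_2(X)}=1$ and
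\begin{equation}\label{weakV}
\Big\|\sum_pa_px_{i,p}\Big\|\le s|a|\qquad\text{for all }a.
\end{equation}
Let $\Gamma\subset L_2(X)$ be the space associated with all the variables $\gamma_{i,p}$.

\emph{Normalization.} Let $\mathcal C\subset[0,1]^n$ be the convex hull of the compact set of all points $(|\xi(V_i)|^2)_i$ with $\|\xi\|_{\Gamma^*}\le1$. Let $(c_i)\in\mathcal C$ maximize $\sum\theta_i\log c_i$. Then $c_i>0$, and differentiation along segments gives $\sum\theta_ic_i'/c_i\le1$ for all $(c_i')\in\mathcal C$. In particular $c_i\ge\theta_i$. Multiply $V_i$ by $(\theta_i/c_i)^{1/2}$, which preserves (\ref{weakV}). After this change, $\sum_i|\xi(V_i)|^2\le1$ on the unit ball of $\Gamma^*$, that is,
\begin{equation}\label{upV}
\Big\|\sum_ia_iV_i\Big\|_{L_2(X)}\le|a|.
\end{equation}
Moreover, there is a finitely valued random element $\xi$ of this ball with $\me_\xi|\xi(V_i)|^2=\theta_i$ for all $i$.

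\emph{The dual vectors.} Write $\xi=\sum_i\xi_i$, where $\xi_i$ acts only on the coefficients of the variables $\gamma_{i,p}$ with first index $i$. By the symmetry of these variables, $\|\sum\eps_i\xi_i\|\le1$ for all signs $\eps_i$. Put $\zeta_i=\theta_i^{-1/2}\,\me_\xi\big[\overline{\xi(V_i)}\,\xi_i\big]$. Then $\zeta_i(V_i)=\theta_i^{1/2}$. Averaging over independent signs, we have
\[
\sum_ia_i\zeta_i=\me_\xi\me_\eps\Big[\Big(\sum_i\eps_ia_i\theta_i^{-1/2}\,\overline{\xi(V_i)}\Big)\sum_{i'}\eps_{i'}\xi_{i'}\Big],
\]
so $\|\sum a_i\zeta_i\|\le|a|$ by the Cauchy--Schwarz inequality. Let $(y_{i,p})_p$ be the family in $X^*$ which represents $\zeta_i$, and put $W_i=\sum_p\overline{\gamma_{i,p}}\,y_{i,p}$. Then $\me\,W_i(V_i)=\theta_i^{1/2}$, and (\ref{kconv}) gives
\begin{equation}\label{upW}
\Big\|\sum_ia_iW_i\Big\|_{L_2(X^*)}\le k_X|a|.
\end{equation}

We also need the analogue of (\ref{weakV}) for $W_i$. For each $i$, choose an orthonormal basis of the coefficient space such that each basis vector maximizes $\|\sum_pa_py_{i,p}\|$ among the unit vectors $a$ orthogonal to its predecessors. After a unitary change of the variables $(\gamma_{i,p})_p$, which preserves (\ref{weakV}), we may assume that this is the standard basis. By (\ref{kconv}) and (\ref{upW}), at most $(C_Xk_X/s')^q$ of the $y_{i,p}$ have norm greater than $s'$. Replace these by zero. By the choice of the basis we then have
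\begin{equation}\label{weakW}
\Big\|\sum_pa_py_{i,p}\Big\|\le s'|a|\qquad\text{for all }a.
\end{equation}
The replacement is a conditional expectation, so (\ref{upW}) persists. It changes $\me\,W_i(V_i)=\sum_py_{i,p}(x_{i,p})$ by at most $(C_Xk_X/s')^qk_Xs$, and we take $s$ so small that this is at most $s'$.

\emph{Sampling.} For $l\le M$ let $(V_{i,l},W_{i,l})_i$ be independent copies of $(V_i,W_i)_i$, and let $a\in\mc^{nM}$ be a unit vector. The sum $\sum a_{i,l}V_{i,l}$ has the same distribution as $\sum_i(\sum_l|a_{i,l}|^2)^{1/2}V_i$. So its norm has mean at most $1$, by (\ref{upV}). By (\ref{weakV}) this norm is an $s$-Lipschitz function of the Gaussian variables, and the Gaussian Poincar\'e inequality bounds its variance by $s^2$. In the same way, (\ref{upW}) and (\ref{weakW}) show that $\|\sum a_{i,l}W_{i,l}\|$ has mean at most $k_X$ and variance at most $s'^2$. Finally, the mean of $W_{i,l}(V_{i',l'})$ is within $s'$ of $\theta_i^{1/2}\delta_{ii'}\delta_{ll'}$, and its variance is
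\[
\sum_{p,p'}|y_{i,p}(x_{i',p'})|^2=\me\sum_{p'}|W_i(x_{i',p'})|^2\le s^2k_X^2.
\]

Apply Chebyshev's inequality to these pairings, and to the two norms with $a$ in a fixed finite $1/3$-net of the unit sphere. If $s'$ is small, there is an outcome for which the maps $a\mapsto\sum a_{i,l}V_{i,l}$ and $a\mapsto\sum a_{i,l}W_{i,l}$ have norms at most $2$ and $2k_X$, and the matrix of pairings is as close as we wish to the invertible matrix $(\theta_i^{1/2}\delta_{ii'}\delta_{ll'})$. Correcting the functionals by a matrix close to the identity, we obtain $v_{i,l}\in Y_i$ and $\hat w_{i,l}\in X^*$ with
\[
\Big\|\sum a_{i,l}v_{i,l}\Big\|\le2|a|,\quad
\Big\|\sum a_{i,l}\hat w_{i,l}\Big\|\le3k_X|a|,\quad
\hat w_{i,l}(v_{i',l'})=\theta_i^{1/2}\delta_{ii'}\delta_{ll'}.
\]
Put $w_{i,l}=\theta_i^{-1/2}\hat w_{i,l}$. The resulting biorthogonal system is bounded independently of $M$ and $\eta$, and $\|(T-\mu_i)v_{i,l}\|\le\eta$. Since $\kappa_iw_{i,l}=\kappa\hat w_{i,l}$, the operator in (\ref{perm}) factors through $\ell_2^{nM}$ with norm at most $6k_X\kappa$.
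\end{proof}

\subsection{Spaces with the uniform approximation property}

Now there may be no good projection onto the span of the approximate eigenvectors, so the range of $S$ has to be larger than this span. The main difficulty is then (S4). We obtain it from Ramsey's theorem, in the spirit of Brunel and Sucheston \cite{BS}, and an averaging argument.

\begin{prop}\label{Uprop}
If $X$ has the uniform approximation property with constant $\Lambda$, then every $T\in\bdd(X)$ admits shifts with constant $3\Lambda$.
\end{prop}

\begin{proof}
It suffices to treat the case where all $\kappa_i$ equal $1$, with the stronger bound $\|S\|\le3\Lambda$. Indeed, for general weights with maximum $\kappa_*$, we then multiply $S$ by $\kappa_*$, $h^{\nu,t}$ by $(\kappa_*/\kappa_i)^{t-1}$ and $\varphi^{\nu,t}$ by $(\kappa_i/\kappa_*)^{t-1}$. Fix $N$, $D$ and $F$, and let $H$ be a large even integer.

\emph{Approximate eigenvectors.} Lemma \ref{mazur} gives unit vectors $g_k^\nu$, for $k\in\mn$ and $\nu=(i,j)$, with $\|(T-\mu_i)g_k^\nu\|\le1/k$. Ordered first by $k$ and then by $\nu$, they form a basic sequence with constant at most $2$. After passing to a subsequence in $k$, we may assume by \cite{BS} that the limits
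\[
\|a\|_\nu=\lim_{k_1\to\infty,\ k_1<k_2<\cdots}\Big\|\sum_pa_pg^\nu_{k_p}\Big\|
\]
exist for all finitely supported sequences $a$. The right shift $\Theta$ is an isometry for the norm $\|\cdot\|_\nu$. It is not surjective on the completion, since $|a_1|\le2\|a\|_\nu$. So its spectrum is the closed unit disk, and $-1$ is an approximate eigenvalue. Choose finitely supported $a^\nu$ with
\begin{equation}\label{alt}
\|a^\nu\|_\nu=1,\qquad\|\Theta a^\nu+a^\nu\|_\nu\le H^{-2}.
\end{equation}
Shifting them to the right, we arrange that the $a^\nu$ are supported in pairwise disjoint subintervals of $[H,L]$, for some integer $L$.

\emph{Stabilization.} Let $\fp\subset\mn$ have $(N-1)L$ elements. There is an operator $U_\fp$ of norm at most $\Lambda$ which fixes all $g_k^\nu$ with $k\in\fp$, and whose range lies in a subspace $E_\fp$ of dimension $r$, with $r$ independent of $\fp$. An Auerbach basis gives an isomorphism $J_\fp:\mc^r\to E_\fp$ with $\|z\|_\infty\le\|J_\fp z\|\le\|z\|_1$. Put $P_\fp=J_\fp^{-1}U_\fp$. Each of the following objects ranges over a totally bounded set, where functions are compared in the uniform metric:
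\[
\big(\|J_\fp z\|\big)_{\|z\|_\infty=1},\qquad P_\fp|_D,\qquad P_\fp g_k^\nu,\qquad\big(P_\fp R(\lambda)J_\fq\big)_{\lambda\in F}.
\]
Say that two pairs $(\fp,\fq)$, or two pairs $(\fp,\{k\})$, have the same \emph{pattern} if an increasing bijection between their unions carries one pair to the other. There are finitely many patterns. So, given $\eps>0$, Ramsey's theorem provides an infinite set $\mathcal I\subset\mn\cap[1/\eps,\infty)$ such that, for indices in $\mathcal I$ and up to an error $\eps$, the first two objects do not depend on $\fp$ and the last two depend only on $\nu$ and the pattern.

From now on all indices lie in $\mathcal I$, and $o(1)$ refers to $\eps\to0$ with $H$, the $a^\nu$, $L$ and $r$ fixed. We give $\mc^r$ the norm $\|J_{\fp_0}z\|$ for one fixed $\fp_0\subset\mathcal I$. Then
\begin{equation}\label{JP}
\|J_\fp\|\le1+o(1),\qquad\|P_\fp\|\le\Lambda+o(1).
\end{equation}
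If $k\in\fp$ and $k'\in\fq$ occupy the same position in these sets, then
\begin{equation}\label{move}
J_\fq P_\fp g_k^\nu=J_\fq P_\fq g_{k'}^\nu+o(1)=g_{k'}^\nu+o(1).
\end{equation}

\emph{The shift.} Divide the first $N(L+H)$ elements of $\mathcal I$ into $N$ consecutive blocks of length $L+H$, and let $k(t,p)$ be the $p$th element of block $t$. Put
\[
h^{\nu,t}=\sum_pa_p^\nu\,g^\nu_{k(t,p)}.
\]
These vectors have norm $1+o(1)$, and $(T-\mu_i)h^{\nu,t}=o(1)$. They are supported on disjoint intervals of our basic sequence, so they have biorthogonal functionals $\varphi^{\nu,t}\in X^*$ of norm at most $5$.

Let $u$ and $v$ be independent and uniformly distributed in $\{0,\dots,H-1\}^{N-1}$, and define
\begin{align*}
\fp(u)&=\{k(t,u_t+p):1\le t<N,\ 1\le p\le L\},\\
\fq(v)&=\{k(t+1,v_t+p):1\le t<N,\ 1\le p\le L\}.
\end{align*}
We set
\[
S=\me\big[\Phi(u,v)\,J_{\fq(v)}P_{\fp(u)}\big],\qquad\Phi(u,v)=\prod_{t<N}\big(1+(-1)^{u_t+v_t}\big)-1.
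\]
The product is non-negative and has mean $1$. Hence $\me|\Phi|\le2$, and (\ref{JP}) gives $\|S\|\le2\Lambda+o(1)$.

If $x\in D$ or $x=h^{\nu,N}$, then $P_{\fp(u)}x$ is independent of $u$ up to $o(1)$. Since $\me_u\Phi(u,v)=0$, we get $Sx=o(1)$, uniformly on $D$. For $t<N$, formulas (\ref{move}) and (\ref{alt}) give
\begin{align*}
J_{\fq(v)}P_{\fp(u)}h^{\nu,t}&=\sum_pa_p^\nu\,g^\nu_{k(t+1,\,p-u_t+v_t)}+o(1)\\
&=(-1)^{u_t+v_t}h^{\nu,t+1}+e,\qquad\|e\|\le H^{-1}+o(1).
\end{align*}
As $\me[\Phi\cdot(-1)^{u_t+v_t}]=1$, it follows that $\|Sh^{\nu,t}-h^{\nu,t+1}\|\le2/H+o(1)$.

\emph{Approximate nilpotency.} For $A\subset\{1,\dots,N-1\}$ put $\chi_A(u)=\prod_{t\in A}(-1)^{u_t}$ and
\[
P^A=\me\big[\chi_A(u)P_{\fp(u)}\big],\qquad J^A=\me\big[\chi_A(v)J_{\fq(v)}\big].
\]
Expanding $\Phi$ gives $S=\sum_{A\neq\emptyset}J^AP^A$. We claim that for $\lambda\in F$
\begin{equation}\label{orth}
\|P^AR(\lambda)J^B\|\le\frac{2\Lambda\|R(\lambda)\|}H+o(1)\qquad\text{unless }A\subset B+1.
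\end{equation}
The operator on the left is the mean of $\chi_A(u)\chi_B(v)P_{\fp(u)}R(\lambda)J_{\fq(v)}$, and the pattern of $(\fp(u),\fq(v))$ depends only on the differences $u_t-v_{t-1}$ with $2\le t<N$. Suppose that $t\in A$ and $t-1\notin B$. If $t=1$, then averaging over $u_1$ leaves only $o(1)$. If $t\ge2$, fix all variables except $u_t$ and $v_{t-1}$. Along each of the $2H-1$ diagonals $u_t-v_{t-1}=\mathrm{const}$, the pattern is constant and the sign alternates. So, up to $o(1)$, all but at most $2H-1$ of the $H^2$ terms cancel. With (\ref{JP}) this proves (\ref{orth}).

Now $(SR(\lambda))^N$ is the sum, over all non-empty sets $A_1,\dots,A_N$, of the products
\[
J^{A_N}\big(P^{A_N}R(\lambda)J^{A_{N-1}}\big)\cdots\big(P^{A_2}R(\lambda)J^{A_1}\big)P^{A_1}R(\lambda).
\]
The inclusions $A_{l+1}\subset A_l+1$ cannot all hold, for they would imply $\min A_N\ge N$. So each product contains a factor to which (\ref{orth}) applies. Therefore $\|(SR(\lambda))^N\|\le C/H+o(1)$ on $F$, where $C$ depends only on $N$, $\Lambda$ and $\max_F\|R\|$. Choosing first $H$ large and then $\eps$ small, we obtain (S1)--(S4) with $b=5$.
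\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Proposition \ref{Kprop} or \ref{Uprop}, all operators on $X$ admit shifts with the same constant. Apply Theorem \ref{abstract} with any sufficiently large $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume that $\spr(T)>0$. For $\delta=2\spr(T)$ we have $F_\delta\subset\rho(T)$ and $\omega(\delta)=4\sqrt\pi\spr(T)$. Finite rank perturbations of $T$ are again Riesz operators. So in cases (i) and (ii) the assertion follows from Theorem \ref{abstract}, with the sign of $K$ reversed, and Propositions \ref{Kprop}, \ref{Uprop} and \ref{cotype}. In case (iii) we apply this argument to $T^*$. By Proposition \ref{cotype} and Remark \ref{dual}, the resulting perturbation is the adjoint of an approximable operator $K$ on $X$, and $\sigma(T-K)=\sigma(T^*-K^*)=\{0\}$. Finally, by Theorem \ref{cc}, a space with the approximation property satisfies one of (i)--(iii).
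\end{proof}

\section{Remarks on the scope of the results}

The largest modulus of a point of $\sigma_W(T)$ is the essential spectral radius $\spr_e(T)$. This gives the first part of the following corollary.

\begin{corollary}\label{cor}
Let $T\in\bdd(X)$.
\begin{enumerate}
\item[(i)] If $X$ is as in Theorem \ref{thmA}, then $\spr(T+K)=\spr_e(T)$ for some compact $K$.
\item[(ii)] If $X$ has the approximation property and $\sigma_W(T)$ is finite, then $\sigma(T+K)=\sigma_W(T)$ for some compact $K$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (ii), note that $\sigma(T)$ can accumulate only at $\sigma_W(T)$. Split it into finitely many disjoint closed sets, each containing exactly one point $\mu$ of $\sigma_W(T)$. The corresponding spectral subspace is complemented, so it has the approximation property, and $T-\mu$ is a Riesz operator on it. Now apply Theorem \ref{thmB} to each summand.
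\end{proof}

The bound on $\|K\|$ in Theorem \ref{thmB} has the right order in every space.

\begin{example}
Let $T=aP$, where $a>0$ and $P$ is a projection of rank one and norm one. On the circle $|\lambda-a|=a/2$ we have $\|R(\lambda)\|\le6/a$. If $\|K\|<a/6$, then this circle lies in $\rho(T-sK)$ for $0\le s\le1$, so $T-K$ has an eigenvalue inside it. Hence every decomposition (\ref{west}) of $T$ satisfies $\|K\|\ge\spr(T)/6$.
\end{example}

Cases (i)--(iii) of Theorem \ref{thmB}, which do not use \cite{OAI}, apply to many spaces regardless of the approximation property. They include all infinite-dimensional $C^*$-algebras and their duals, since these algebras contain $c_0$. They also include all Banach lattices, since a lattice is $K$-convex when it and its dual have finite cotype \cite[Vol.~II, Section 1.f]{LT}.

The only spaces that can escape Theorem \ref{thmB} are those which are not $K$-convex although $X$ and $X^*$ both have finite cotype. Such spaces were constructed by Pisier \cite{Pisier}, and we assert nothing about them.

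The gap between our two theorems raises a further question. Does (\ref{stampfli}) hold for all operators on every space with a Schauder basis, or on every Banach lattice? By Theorem \ref{abstract} it would be enough to construct shifts in these spaces. By Corollary \ref{cor}, a counterexample on a space with a basis must have an infinite Weyl spectrum.

\end{document}
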